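\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\CI}{\mathrm{CI}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\risk}{risk}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The optimal length of uniformly valid confidence intervals post-model-selection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Confidence intervals that are valid after \emph{any} model selection procedure are usually obtained by multiplying standard errors by the POSI constant of \citet{Berk13}. We determine how much of this factor is necessary. For Gaussian data with known variance, every design and every set of candidate models, the shortest length attainable at a given mean has the order of a capacity, defined by a quadratic minimization problem. With $p$ regressors the capacity is at most $(2p)^{1/4}$, whereas the POSI constant can be of order $\sqrt p$. For random designs the capacity can be logarithmic while the POSI constant is polynomial. The result rests on a converse to the second moment method that holds for every Gaussian detection problem: optimized over priors, that method misses the minimax signal strength by a factor of at most $\sqrt2$, and $\sqrt2$ is best possible. If neither mean nor variance is restricted, as in \citet{BPS20}, the POSI constant is unavoidable at every Gaussian distribution.
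\end{abstract}

\section{Introduction}

A regression model is rarely fixed before the data are seen, and the way in which it was chosen can rarely be written down. \citet{Berk13} therefore asked for confidence intervals that cover the coefficients of the selected model whatever the selection procedure was. They obtained them by replacing the usual quantile with a larger number $K$, the POSI constant. \citet{BPS20} extended the construction to non-Gaussian data and general misspecified models. The main objection to these intervals is their length, since $K$ can grow like the square root of the number $p$ of regressors.

The usual reply is that an analyst who hunts for significance uses up the whole error probability, so that $K$ cannot be lowered. This argument concerns intervals of fixed width centered at the least squares estimator. It leaves open the more basic question of what validity after arbitrary selection costs when \emph{all} interval procedures are admitted.

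We answer this question for Gaussian data and for every design and candidate set. Let $\|\theta\|_W$ be the largest standardized coefficient that a mean vector $\theta$ produces in any candidate model, and put
\[
\kappa=\sup\Big\{r:\ \inf_\pi\iint e^{\ip{\theta}{\vartheta}}\,d\pi(\theta)\,d\pi(\vartheta)\le2\Big\},
\]
where $\pi$ ranges over the probability measures on $\{\theta:\|\theta\|_W\ge r\}$. When the variance is known, the capacity $\kappa$ takes the place of $K$. At no mean can a valid procedure have all its intervals of smaller order than $\kappa$ standard errors. At any prescribed mean the order $\kappa$ is attained (Theorem~\ref{thm:length}), and a single procedure attains it at all means that a pilot selector places in a small model (Theorem~\ref{thm:adapt}). The constants depend on neither the design nor the number of models, and the intervals are valid for all means and all selection procedures in finite samples.

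The gain can be large. For a Gaussian random design with $n$ rows and all submodels as candidates,
\[
K\asymp\sqrt{\log p}+\frac{p}{\sqrt n},\qquad\kappa\asymp\sqrt{\log p}+\frac{p^{3/4}}{\sqrt n}.
\]
For $n=p^{3/2}$, arbitrary selection thus costs only the order of a Bonferroni correction for $p$ coefficients, although $K\asymp p^{1/4}$.

That $\kappa$ is a lower bound follows from the second moment method, the standard device for proving that a signal cannot be detected. The difficulty is the converse. Second moments can be inflated by rare events, and matching upper bounds have been constructed one problem at a time. Our main theorem (Theorem~\ref{thm:converse}) shows that the method is never far off in a Gaussian shift model. For an arbitrary set of alternatives in arbitrary dimension, if no prior has a bounded second moment, then the alternatives can be detected once they are multiplied by any factor larger than $\sqrt2$. No smaller factor has this property. The theorem determines the minimax separation rate for testing a Gaussian mean against any alternative, and so is of interest beyond model selection.

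Section~\ref{sec:theory} develops the general theory. Section~\ref{sec:appl} applies it to orthogonal and random designs and treats unknown variance. Section~\ref{sec:concl} concludes. The proofs are in Appendices~\ref{app:aux}--\ref{app:appl}.

\subsection{Related work}

The size of $K$ was studied by \citet{Berk13} and \citet{BBN18}. \citet{Kuch18} showed that validity after arbitrary selection is equivalent to simultaneous coverage. Shorter intervals have been obtained by restricting or randomizing the selection procedure \citep{Lee16,ZJ23,ZF24}. We impose no such restriction.

That valid confidence sets can be short at chosen parameters goes back to \citet{Pratt61}. For the Euclidean norm, the radius $p^{1/4}$ and the link with testing are due to \citet{Li89}, \citet{Baraud04} and \citet{RV06}; see \citet{NvdG13} for sparse regression. We use their scheme of a pilot fit followed by a test. The upper bound of order $p^{1/4}$ can be deduced from these papers. They do not give the optimal length for the design-dependent norm $\|\cdot\|_W$.

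The second moment method is treated in \citet{IS03}. \citet{ABDL10} gave general upper and lower bounds for structured alternatives, which need not match. Gaps of a factor $\sqrt2$ were found in particular matrix and tensor models by \citet{Banks18} and \citet{PWB20}, and closed in several of them by conditioning arguments adapted to the model. The exponent $1/2$ also appears in an energy criterion for Gaussian multiplicative chaos proposed by Kahane, which fails as an exact criterion \citep{ST94}. In that setting \citet{Shamov16} derived polynomial moments of $\ip\theta\vartheta$ from absolute continuity. We are not aware of an earlier converse to the second moment method that holds for all alternatives.

Our proof starts from the familiar truncated second moment. The new step is a general bound on what the truncation removes. It uses the inequality of \citet{Ehrhard83} to reduce a convex function of a Gaussian vector to one dimension, as in \citet{PV18} and \citet{Chen23}, and then a one-dimensional contraction argument of the type of \citet{Caffarelli00}.

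\section{Optimal length post-model-selection: A general theory}\label{sec:theory}

\subsection{Framework and problem description}

We observe $y\sim N(\mu,I_p)$, with $\mu\in\R^p$ unrestricted. A finite set $W$ of unit vectors spanning $\R^p$ is given, and the targets are $\ip w\mu$, $w\in W$. Each candidate model corresponds to a subset of $W$.

Regression fits into this framework as follows. Let $Y\sim N(m,\sigma^2I_n)$ with $\sigma$ known, and let $X$ be a design matrix. For a candidate set $M$ of linearly independent columns and $j\in M$, let $w_{j,M}$ be the normalized residual of column $j$ on the other columns in $M$. The least squares estimator of coefficient $j$ in model $M$, divided by its standard error, is $\ip{w_{j,M}}Y/\sigma$. Its model-specific target, on the same scale, is $\ip{w_{j,M}}m/\sigma$. Take for $y$ and $\mu$ the projections of $Y/\sigma$ and $m/\sigma$ onto the span of the $w_{j,M}$, so that $p\le\operatorname{rank}(X)$. The remaining component of $Y$ is independent of $y$ and acts only as a source of randomization. No candidate model needs to be correct.

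A family of possibly randomized intervals $(\CI_w)_{w\in W}$ is \emph{valid} at level $1-\alpha$ if
\begin{equation}\label{eq:valid}
\inf_{\mu\in\R^p}\P_\mu\big(\ip w\mu\in\CI_w\text{ for all }w\in W\big)\ge1-\alpha .
\end{equation}
This implies coverage of all targets in the selected model, for every selection procedure based on the data and the intervals. It is also necessary for that, because for each $\mu$ there is a procedure that selects a model with an uncovered target whenever one exists.

We measure precision by the \emph{margin}
\[
\Delta(\mu)=\inf\big\{h\ge0:\ \CI_w\subseteq[\ip w\mu-h,\ip w\mu+h]\text{ for all }w\in W\big\}.
\]
The longest interval has length at most $2\Delta(\mu)$, and at least $\Delta(\mu)$ on the coverage event. For $\alpha,\beta>0$ with $\alpha+\beta<1$, the optimal margin is
\[
R_{\alpha,\beta}=\inf\big\{h:\ \text{some family satisfying \eqref{eq:valid} has }\P_{\mu_0}(\Delta(\mu_0)\le h)\ge1-\beta\big\}.
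\]
By translation, it does not depend on the point $\mu_0$.

\subsection{Notation}

We write $|x|$ for the Euclidean norm and $\|x\|_W=\max_{w\in W}|\ip wx|\le|x|$. The standard Gaussian measure on $\R^p$ is $\gamma$, and $Z\sim\gamma$. The standard normal density and distribution function are $\phi$ and $\Phi$. The POSI constant $K_{1-\alpha}$ is the $(1-\alpha)$-quantile of $\|Z\|_W$, and the POSI intervals are $\ip wy\pm K_{1-\alpha}$.

For a Borel probability measure $\pi$ on $\R^p$, let $Q_\pi$ be the law of $\theta+Z$, where $\theta\sim\pi$ is independent of $Z$. Its density with respect to $\gamma$ and its affinity with $\gamma$ are
\[
L_\pi(x)=\int e^{\ip\theta x-|\theta|^2/2}\,d\pi(\theta),\qquad\omega(\pi)=\int\min(L_\pi,1)\,d\gamma .
\]
Thus $1-\omega(\pi)$ is the total variation distance between $Q_\pi$ and $\gamma$. We write $\pi_A$ for $\pi$ conditioned on $A$. For a nonempty Borel set $\Theta\subseteq\R^p$, the \emph{energy} and the \emph{testing risk} are
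\[
\En(\Theta)=\inf_{\pi(\Theta)=1}\iint e^{\ip\theta\vartheta}\,d\pi(\theta)\,d\pi(\vartheta),\qquad
\risk(\Theta)=\inf_\psi\Big[\E_0\psi+\sup_{\theta\in\Theta}\E_\theta(1-\psi)\Big],
\]
where $\psi:\R^p\to[0,1]$ ranges over tests. The double integral equals $\int L_\pi^2\,d\gamma\ge1$. Finally, the \emph{capacities} of $W$ are
\[
\kappa_B=\sup\{r\ge0:\En(\Theta_r)\le B\},\qquad\Theta_r=\{\theta:\|\theta\|_W\ge r\},\qquad B>1,
\]
and $\kappa=\kappa_2$. Like the POSI constant, they depend only on the correlation matrix $(\ip w{w'})_{w,w'\in W}$ of the estimators.

\subsection{Discussion}

Coverage in \eqref{eq:valid} is uniform in $\mu$, while length is assessed at individual means. Only in this sense can the POSI intervals be improved. Indeed, suppose that a valid family has $\P_\mu(\Delta(\mu)\le h)\ge1-\beta$ for \emph{all} $\mu$. Any $\hat\mu$ compatible with all the intervals then satisfies $\|\hat\mu-\mu\|_W\le h$ with probability at least $1-\alpha-\beta$. Since $y$ is minimax under bowl-shaped loss, $h\ge K_{1-\alpha-\beta}$. The POSI constant therefore describes the worst mean. The quantity $R_{\alpha,\beta}$ describes the part of the cost that is present at every mean, including the simple ones that motivate model selection.

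\subsection{A converse to the second moment method}

If $\int L_\pi^2\,d\gamma$ is bounded, then $Q_\pi$ cannot be told from $\gamma$ with vanishing error. The following theorem reverses this implication, with constants that do not depend on the dimension.

\begin{theorem}\label{thm:converse}
Let $\pi$ be a Borel probability measure on $\R^p$ and $\omega=\omega(\pi)$. There is a closed set $A$ with $\pi(A)\ge\omega/4$ such that, for every $s\in(0,1/2)$,
\[
\iint e^{s\ip\theta\vartheta}\,d\pi_A(\theta)\,d\pi_A(\vartheta)\ \le\ (4/\omega)^{9/(1-2s)} .
\]
\end{theorem}

Only the signal is conditioned, and not the noise. For $s>1/2$ no bound in terms of $\omega$ and $s$ is possible (Proposition~\ref{prop:orth}).

\begin{corollary}\label{cor:risk}
For every $p$, every nonempty Borel set $\Theta\subseteq\R^p$ and every $s\in(0,1/2)$,
\[
\frac1{1+\En(\Theta)}\ \le\ \risk(\Theta)\ \le\ 4\,\En(\sqrt s\,\Theta)^{-(1-2s)/9}.
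\]
In particular, for sets $\Theta^{(n)}\subseteq\R^{p_n}$ and every $\lambda>\sqrt2$,
\[
\risk(\Theta^{(n)})\to0\quad\Longrightarrow\quad\En(\Theta^{(n)})\to\infty\quad\Longrightarrow\quad\risk(\lambda\Theta^{(n)})\to0 .
\]
\end{corollary}

\begin{remark}\label{rem:energy}
The energy is much easier to handle than the risk.

(i) If a group of orthogonal maps acts transitively on a finite set $\Theta$, then the uniform prior is optimal, because $\pi\mapsto\int L_\pi^2\,d\gamma$ is convex and invariant. The detection threshold is then determined, within a factor $\sqrt2$, by the law of the inner product of two random elements.

(ii) For finite sets, increasing all inner products increases the energy. Corollary~\ref{cor:risk} thus yields a comparison principle for detection problems.

(iii) Let $f\in L^2(\gamma)$ be bounded below, with $\E_0f=0$ and $\E_\theta f\ge1$ for all $\theta\in\Theta$. Applying the Cauchy--Schwarz inequality to $1\le\int f(L_\pi-1)\,d\gamma$ gives
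\begin{equation}\label{eq:dual}
\En(\Theta)\ge1+1/\E_0f^2 .
\end{equation}
To prove that a good test exists, one therefore needs only the mean of a statistic under the alternatives and its variance under the null.
\end{remark}

\subsection{Confidence intervals post-model-selection}

\subsubsection{The optimal margin}

\begin{theorem}\label{thm:length}
Let $W$ be arbitrary and $\alpha,\beta>0$ with $\alpha+\beta<1$.
\begin{enumerate}
\item[(a)] Every family that is valid at level $1-\alpha$ satisfies, for all $\mu\in\R^p$, $B>1$ and $h<\kappa_B$,
\[
\P_\mu(\Delta(\mu)\le h)\le\alpha+\tfrac12\sqrt{B-1}.
\]
\item[(b)] Let $s\in(0,1/2)$, $B_2=(16/\min(\alpha,\beta))^{9/(1-2s)}$, $r>\kappa_{B_2}/\sqrt s$ and $\mu_0\in\R^p$. There is a family that is valid at level $1-\alpha$, is always contained in the POSI intervals of level $1-\alpha/2$, and satisfies $\P_{\mu_0}(\Delta(\mu_0)\le r)\ge1-\beta$.
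\end{enumerate}
Consequently, with $B_1=1+(1-\alpha-\beta)^2$,
\begin{equation}\label{eq:main}
\kappa_{B_1}\le R_{\alpha,\beta}\le\kappa_{B_2}/\sqrt s
\qquad\text{and}\qquad
c\,\kappa\le R_{\alpha,\beta}\le C\,\kappa,
\end{equation}
where $c,C>0$ depend only on $\alpha$ and $\beta$.
\end{theorem}

The next result shows that the choice of $B$ affects only constants, and compares the capacity with the POSI constant.

\begin{proposition}\label{prop:kappa}
For $1<B\le B'$ we have $\kappa_B\le\kappa_{B'}\le\kappa_B\sqrt{\log B'/\log B}$. If $W$ contains $q\ge1$ mutually orthogonal vectors, then
\[
\max\Big\{\sqrt{\log(1+q)},\ \frac{K_{1/2}}{\sqrt3\,(2p)^{1/4}}\Big\}\ \le\ \kappa\ \le\ \min\big\{2K_{4/5},\ (2p)^{1/4}\big\}.
\]
\end{proposition}

In particular, $\kappa\asymp p^{1/4}$ for every design whose POSI constant has the largest possible order $\sqrt p$.

\subsubsection{Intervals based on a pilot model}

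The point $\mu_0$ need not be guessed in advance. Draw $\xi\sim\gamma$ independently of $y$, and put
\begin{equation}\label{eq:split}
y_1=y+\xi,\qquad y_2=y-\xi .
\end{equation}
These are independent $N(\mu,2I_p)$ vectors. The split is internal to the construction of the intervals. The analyst still selects a model from all the data, in any way.

\begin{theorem}\label{thm:adapt}
Let $\alpha\in(0,1)$, and let $\hat S$ be an affine subspace of $\R^p$ chosen measurably from $y_1$. There is a family that is valid at level $1-\alpha$ and always contained in the POSI intervals of level $1-\alpha/2$ such that, for every $\mu$, with probability at least $1-\alpha$,
\[
\Delta(\mu)\le C\Big\{\kappa\big(\sqrt{\log(2/\alpha)}+\dist(\mu,\hat S)\big)+\sqrt{\dim\hat S}\Big\}.
\]
Here $C$ is a universal constant and $\dist$ is Euclidean distance.
\end{theorem}

For example, $\hat S$ may be the span of the regressors kept by a screening procedure. The optimal order $\kappa$ is attained whenever $O(\kappa^2)$ regressors are kept and their span is within bounded distance of $\mu$. A poor pilot model does not affect validity.

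\section{Applications}\label{sec:appl}

In Sections~\ref{sec:orth} and \ref{sec:random}, $X$ has $p$ linearly independent columns and every nonempty set of columns is a candidate model. Then $W$ contains the Gram--Schmidt basis of the columns, so that $q=p$ in Proposition~\ref{prop:kappa}.

\subsection{Inference post-model-selection when the regressors are orthogonal}\label{sec:orth}

Here $W$ is an orthonormal basis and $K_{1-\alpha}\sim\sqrt{2\log p}$. This case shows that the factor $\sqrt2$ cannot be reduced.

\begin{proposition}\label{prop:orth}
Let $W$ be an orthonormal basis and let $B,\alpha,\beta$ be fixed. As $p\to\infty$,
\[
\kappa_B\sim\sqrt{\log p},\qquad R_{\alpha,\beta}\sim\sqrt{2\log p}.
\]
For $s>1/2$, the left-hand side in Theorem~\ref{thm:converse} cannot be bounded by a function of $\omega$ and $s$ that stays bounded as $\omega\to1$. The last implication in Corollary~\ref{cor:risk} fails for every $\lambda<\sqrt2$.
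\end{proposition}

\subsection{Inference post-model-selection when the design is randomly generated}\label{sec:random}

The intervals of Section~\ref{sec:theory} use a minimax test and are not explicit. For many designs the following ones are enough. They combine the confidence ball of \citet{RV06} with the idea of \citet{BBN18} of comparing $w_{j,M}$ with the normalized column $v_j=w_{j,\{j\}}$. Let $\hat\mu$ be any estimator computed from $y_1$ in \eqref{eq:split}, and put
\[
c_\alpha=2\sqrt{p/\alpha}+4/\alpha,\qquad\hat r^2=4\big(\tfrac12|y_2-\hat\mu|^2-p+c_\alpha\big)_+,\qquad\delta(X)=\max_{j,M}|w_{j,M}-v_j| .
\]
For $w=w_{j,M}$ define
\begin{equation}\label{eq:explicit}
\CI_{j,M}=\ip{v_j}y+\ip{w-v_j}{\hat\mu}\ \pm\ \Big(\sqrt{2\log(4p/\alpha)}+|w-v_j|\,\hat r\Big).
\end{equation}

\begin{proposition}\label{prop:explicit}
The intervals \eqref{eq:explicit} are valid at level $1-\alpha$. For every $\mu$, with probability at least $1-\alpha$,
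\[
\Delta(\mu)\le C\big\{\sqrt{\log(2p)}+\delta(X)\,(p^{1/4}+|\hat\mu-\mu|)\big\},
\]
where $C$ depends only on $\alpha$.
\end{proposition}

In the next theorem, targets and coverage are conditional on the design.

\begin{theorem}\label{thm:random}
Let $X\in\R^{n\times p}$ have independent standard normal entries and fix $\alpha\le1/2$. There is a universal $C_0$ such that, if $p\to\infty$ and $n\ge C_0p$, then with probability tending to one
\[
K_{1-\alpha}\asymp\sqrt{\log p}+\frac p{\sqrt n},\qquad
\kappa\asymp\sqrt{\log p}+\frac{p^{3/4}}{\sqrt n},\qquad
\delta(X)\lesssim\sqrt{\frac pn}.
\]
The implied constants depend only on $\alpha$.
\end{theorem}

For any design, the penalized least squares estimator of \citet{BM01} has $\E|\hat\mu-\mu|^2\lesssim s_0\log(ep)$ whenever $\mu$ lies in the span of $s_0\ge1$ columns. With this pilot, and for the designs of Theorem~\ref{thm:random}, the intervals \eqref{eq:explicit} have margin $O_\P(\kappa)$ uniformly over all means with $s_0\log p\le\sqrt p$. By Theorem~\ref{thm:length}(a) they are of optimal order at each of these means. No condition on the size of the nonzero coefficients is needed.

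\subsection{Inference post-model-selection when the variance is unknown}

Suppose first, as in \citet{Berk13}, that an estimator $\hat\sigma^2\sim\sigma^2\chi^2_\nu/\nu$ is available which is independent of the projection of $Y$. Our intervals can be computed with $\hat\sigma$ in place of $\sigma$. Put $t=\hat\sigma^2/\sigma^2$. Given $\hat\sigma$, Pinsker's inequality bounds the total variation distance between the true and the assumed law of the projection by $\{p(t-1-\log t)/4\}^{1/2}$. Since $\E(t-1-\log t)\le2/\nu$, the guarantees for coverage and for the margin, the latter in units of $\hat\sigma$, lose at most $\sqrt{p/(2\nu)}$ in probability. The gains therefore persist when $\nu/p\to\infty$.

\citet{BPS20} dispense with such an estimator and leave mean and variance unrestricted. The answer is then different.

\begin{proposition}\label{prop:unknown}
Suppose that intervals for the model-specific coefficients are computed from $Y$ and have simultaneous coverage at least $1-\alpha$ under $N(m,\sigma^2I_n)$ for all $m\in\R^n$ and $\sigma>0$. Then, under each of these distributions, their margin in units of the true standard errors satisfies
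\[
\P(\Delta\le h)\le\alpha+\P(\|Z\|_W\le h)\qquad\text{for all }h\ge0 .
\]
\end{proposition}

A margin that is achieved with probability $1-\beta$ is thus at least $K_{1-\alpha-\beta}$. For comparison, the POSI intervals with the true variance have margin at most $2K_{1-\alpha}$ with probability $1-\alpha$. The proposition applies, with $\alpha+o(1)$ in place of $\alpha$, to the homoskedastic and heteroskedastic classes of \citet[Sections~3.1 and 3.2]{BPS20} whenever these contain the Gaussian laws. In those classes the POSI constant is necessary at every Gaussian distribution, and not only at the worst one.

\section{Conclusion}\label{sec:concl}

Without information on the variance, validity after arbitrary model selection costs the POSI constant. With a known or accurately estimated variance, the unavoidable cost is the capacity $\kappa$, for every design and candidate set. The second statement follows from a general property of Gaussian shift experiments: the second moment method locates the detection threshold within a factor $\sqrt2$.

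Our results concern the longest interval and Gaussian errors. The numerical constants are large, and we do not claim an improvement for small $p$. For general designs we give no efficient algorithm for $\kappa$ or for the optimal intervals. We also do not know whether the term $\kappa\dist(\mu,\hat S)$ in Theorem~\ref{thm:adapt} can always be replaced by $\dist(\mu,\hat S)$.

\appendix

\section{Auxiliary results}\label{app:aux}

We use two classical theorems. The inequality of \citet{Ehrhard83} states that, for closed convex sets $C_0,C_1\subseteq\R^p$ with Gaussian measures in $(0,1)$ and $t\in[0,1]$,
\begin{equation}\label{eq:ehrhard}
\Phi^{-1}\big(\gamma((1-t)C_0+tC_1)\big)\ge(1-t)\Phi^{-1}(\gamma(C_0))+t\,\Phi^{-1}(\gamma(C_1)).
\end{equation}
The minimax theorem for tests in dominated experiments \citep[Section~16.4]{LeCam86} states that
\begin{equation}\label{eq:lecam}
\risk(\Theta)=\sup_{\pi(\Theta)=1}\omega(\pi).
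\end{equation}

The first lemma says that the trade-off between the two errors in testing $\gamma$ against a Gaussian location mixture has slope at most one on the normal quantile scale.

\begin{lemma}\label{lem:slope}
For a Borel probability measure $\pi$ on $\R^p$, define
\[
T(z)=\Phi^{-1}\big(\inf\{Q_\pi(E):\gamma(E)\ge\Phi(z)\}\big),\qquad z\in\R .
\]
Then $T(z_1)-T(z_0)\le z_1-z_0$ whenever $z_0\le z_1$.
\end{lemma}

\begin{proof}
The function $L_\pi$ is an everywhere finite Laplace transform. Hence $\ell=\log L_\pi$ is convex and real-analytic. If $\ell$ is constant, then $Q_\pi=\gamma$ and $T(z)=z$. Otherwise $\ell$ is unbounded above and its level sets are null sets. Therefore
\[
t\mapsto\Phi^{-1}(\gamma(\ell\le t))
\]
is a continuous increasing bijection from $(\inf\ell,\infty)$ to $\R$. It is concave by \eqref{eq:ehrhard} and the convexity of $\ell$. Its inverse $g$ is thus convex and increasing, and $\ell(Z)$ has the law of $g(N)$ for $N\sim N(0,1)$.

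By the Neyman--Pearson lemma, the infimum defining $T(z)$ is attained at $E=\{\ell\le g(z)\}$. Hence
\[
\Phi(T(z))=\int_{-\infty}^ze^{g(v)}\phi(v)\,dv,\qquad\Phi(-T(z))=\int_z^\infty e^{g(v)}\phi(v)\,dv .
\]
In particular, $T$ is continuously differentiable and $\phi(T(z))T'(z)=e^{g(z)}\phi(z)$.

Fix $z$ and let $\lambda$ be a subgradient of $g$ at $z$. With $c=\exp(g(z)-\lambda z+\lambda^2/2)$ we have $e^{g(v)}\phi(v)\ge c\,\phi(v-\lambda)$ for all $v$, with equality at $v=z$. Writing $u=z-\lambda$ and $T=T(z)$, we obtain
\[
\Phi(T)\ge c\,\Phi(u),\qquad\Phi(-T)\ge c\,\Phi(-u),\qquad T'(z)=c\,\phi(u)/\phi(T).
\]
The ratio $\phi/\Phi$ is decreasing. If $T\le u$, the first inequality therefore gives $\phi(T)\ge c\,\phi(u)$. If $T\ge u$, the second gives $\phi(-T)\ge c\,\phi(-u)$. In both cases $T'(z)\le1$.
\end{proof}

The second lemma shows that a shift which is hard to detect can only rarely make a large set small.

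\begin{lemma}\label{lem:shift}
Let $\pi$ be a Borel probability measure on $\R^p$ and $\eta\in(0,1/4]$. Define $b>0$ by $\Phi(-b)=\eta/2$, and put
\[
C=\{x:L_\pi(x)\le1/(2\eta)\},\qquad A=\{\theta:\gamma(C-\theta)\ge\eta\}.
\]
Then, for every Borel set $G$ with $\gamma(G)\ge\eta$ and every $u\in(0,1)$,
\[
\pi\{\vartheta\in A:\gamma(G-\vartheta)\le u\}\le\eta^{-2}\,\Phi\big(\Phi^{-1}(u)+2b\big).
\]
\end{lemma}

\begin{proof}
Let $S$ be the set on the left, and assume $\pi(S)>0$. Let $Q=Q_{\pi_S}$, and let $T$ be the function of Lemma~\ref{lem:slope} for $\pi_S$. By the definition of $S$, we have $Q(G)\le u$ and $Q(C)\ge\eta$. Since $\gamma(G)\ge\Phi(-b)$, it follows that $T(-b)\le\Phi^{-1}(u)$.

On $C$, the density of $Q$ with respect to $\gamma$ is at most $L_\pi/\pi(S)\le1/(2\eta\,\pi(S))$. Define $z>0$ by $\Phi(-z)=\eta^2\pi(S)$. Every $E$ with $\gamma(E)\ge\Phi(z)$ satisfies
\[
Q(E)\ge Q(C)-Q(C\setminus E)\ge\eta-\frac{\eta^2\pi(S)}{2\eta\,\pi(S)}=\frac\eta2 .
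\]
Thus $T(z)\ge-b$. Lemma~\ref{lem:slope} now gives
\[
\Phi^{-1}(u)\ge T(-b)\ge T(z)-(z+b)\ge-z-2b .
\]
Hence $\eta^2\pi(S)=\Phi(-z)\le\Phi(\Phi^{-1}(u)+2b)$.
\end{proof}

\section{Proofs for Section~\ref{sec:theory}}\label{app:theory}

\subsection{Proof of Theorem~\ref{thm:converse}}

Put $\eta=\omega/4$ and take $b$, $C$ and $A$ from Lemma~\ref{lem:shift}. The set $A$ is closed, because $\theta\mapsto\gamma(C-\theta)$ is continuous. Markov's inequality gives $\gamma(C^c)\le2\eta$. Since $4\eta=\omega\le Q_\pi(C)+\gamma(C^c)$, we get
\[
2\eta\le Q_\pi(C)=\int\gamma(C-\theta)\,d\pi(\theta)\le\pi(A)+\eta .
\]
Hence $\pi(A)\ge\eta$.

Let $D(\theta,\vartheta)=\gamma(C-\theta-\vartheta)>0$. Completing the square, we obtain
\begin{equation}\label{eq:trunc}
\iint e^{\ip\theta\vartheta}D(\theta,\vartheta)\,d\pi(\theta)\,d\pi(\vartheta)=\int_CL_\pi^2\,d\gamma\le\frac1{2\eta}.
\end{equation}
To remove the factor $D$, we bound its negative moments. Put $a=s/(1-s)\in(0,1)$ and $x=1/(1-2s)>1$. Let $N\sim N(0,1)$ and $V=\Phi(N-2b)$.

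For $\theta\in A$, the set $G=C-\theta$ has $\gamma(G)\ge\eta$. Lemma~\ref{lem:shift} therefore gives
\[
\pi\{\vartheta\in A:D(\theta,\vartheta)\le u\}\le\eta^{-2}\,\P(V\le u)
\]
for $u\in(0,1)$, and this is trivial for $u\ge1$. Integrating the tail bound yields
\[
\iint_{A\times A}D^{-a}\,d\pi\,d\pi\le\eta^{-2}\,\E V^{-a}.
\]
We change measure and apply H\"older's inequality with the exponents $(1+a)/(2a)$ and $(1+a)/(1-a)$. As $\Phi(N)$ is uniform on $(0,1)$,
\[
\E V^{-a}=\E\big[\Phi(N)^{-a}e^{-2bN-2b^2}\big]\le\frac2{1-a}\exp\Big(2b^2\,\frac{2a}{1-a}\Big).
\]
Here $2/(1-a)\le2x\le4^x\le\eta^{-x}$ and $2a/(1-a)=2sx\le x$. Also $\Phi(-b)\le\frac12e^{-b^2/2}$ gives $e^{2b^2}\le\eta^{-4}$. Consequently,
\begin{equation}\label{eq:neg}
\iint_{A\times A}D^{-a}\,d\pi\,d\pi\le\eta^{-2-5x}.
\end{equation}

Finally, write $e^{s\ip\theta\vartheta}=(e^{\ip\theta\vartheta}D)^s(D^{-a})^{1-s}$. By H\"older's inequality, \eqref{eq:trunc} and \eqref{eq:neg},
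\[
\iint_{A\times A}e^{s\ip\theta\vartheta}\,d\pi\,d\pi\le(2\eta)^{-s}\big(\eta^{-2-5x}\big)^{1-s}\le\eta^{-2-5x}.
\]
Dividing by $\pi(A)^2\ge\eta^2$ gives the bound $\eta^{-4-5x}\le\eta^{-9x}$.\qed

\subsection{Proof of Corollary~\ref{cor:risk}}

Let $\pi(\Theta)=1$. From $\min(L,1)\ge L/(1+L)$ and Jensen's inequality,
\[
\omega(\pi)\ge\int\frac{dQ_\pi}{1+L_\pi}\ge\frac1{1+\int L_\pi^2\,d\gamma}.
\]
With \eqref{eq:lecam}, this proves the lower bound. The image of $\pi_A$ under $\theta\mapsto\sqrt s\,\theta$ is a probability measure on $\sqrt s\,\Theta$. Theorem~\ref{thm:converse} therefore gives $\En(\sqrt s\,\Theta)\le(4/\omega(\pi))^{9/(1-2s)}$. Solving for $\omega(\pi)$ and using \eqref{eq:lecam} proves the upper bound. For the last implication, take $\Theta=\lambda\Theta^{(n)}$ and $s=\lambda^{-2}$.\qed

\subsection{Proof of Theorem~\ref{thm:length}}

(a) By translation we may assume $\mu=0$. Choose $r>h$ with $\En(\Theta_r)\le B$, and let $F$ be the event that all intervals lie in $[-h,h]$. Under any $\theta\in\Theta_r$, some target is uncovered on $F$, so $\P_\theta(F)\le\alpha$. For every $\pi$ on $\Theta_r$ it follows that
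\begin{equation}\label{eq:lower}
\P_0(F)\le\alpha+1-\omega(\pi).
\end{equation}
Now use $1-\omega(\pi)=\frac12\int|L_\pi-1|\,d\gamma\le\frac12(\int L_\pi^2\,d\gamma-1)^{1/2}$ and take the infimum over $\pi$.

(b) Since $\sqrt s\,r>\kappa_{B_2}$, we have $\En(\sqrt s\,\Theta_r)>B_2$. Corollary~\ref{cor:risk} gives $\risk(\Theta_r)\le\min(\alpha,\beta)/4$. There is thus a test of $0$ against $\Theta_r$ with both error probabilities at most $\min(\alpha,\beta)/2$. Apply it to $y-\mu_0$. If it rejects, report the POSI intervals of level $1-\alpha/2$. If it accepts, intersect them with $\ip w{\mu_0}\pm r$.

For $\|\mu-\mu_0\|_W<r$, the intersection removes no target. For all other $\mu$, the test accepts with probability at most $\alpha/2$. Hence the family is valid. Under $\mu_0$ the test accepts with probability at least $1-\beta$, and then $\Delta(\mu_0)\le r$.

The first pair of inequalities in \eqref{eq:main} follows, because $\alpha+\frac12\sqrt{B_1-1}<1-\beta$. The second pair follows on taking $s=1/4$ and using the first assertion of Proposition~\ref{prop:kappa}, whose proof does not rely on the present theorem.\qed

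\subsection{Proof of Proposition~\ref{prop:kappa}}

Monotonicity in $B$ is clear. For $t\in(0,1]$, Jensen's inequality gives $\En(\Theta_{\sqrt t\,r})\le\En(\Theta_r)^t$. The first assertion follows with $t=\log B/\log B'$.

Let $w_1,\dots,w_q\in W$ be orthogonal. The uniform prior on $rw_1,\dots,rw_q$ shows that
\begin{equation}\label{eq:spike}
\En(\Theta_r)\le1+(e^{r^2}-1)/q,
\end{equation}
so $\kappa^2\ge\log(1+q)$. Next let $\tau^4=1/(2p)$. For the prior $N(0,\tau^2I_p)$, the double integral equals $(1-\tau^4)^{-p/2}\le\sqrt2$. Conditioning on $\{\|\theta\|_W\ge\tau K_{1/2}\}$, which has probability $1/2$, multiplies it by at most $4$. Hence $\tau K_{1/2}\le\kappa_8\le\sqrt3\,\kappa$.

The POSI intervals of level $4/5$ have margin at most $2K_{4/5}$ with probability at least $4/5>1/5+1/2$. Theorem~\ref{thm:length}(a) gives $\kappa\le2K_{4/5}$.

Finally, let $\pi(\Theta_r)=1$ with $r>0$. By the Cauchy--Schwarz inequality,
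\[
\iint e^{-\ip\theta\vartheta}\,d\pi\,d\pi=\int L_\pi(x)L_\pi(-x)\,d\gamma(x)\le\int L_\pi^2\,d\gamma .
\]
Let $\Sigma$ be the second moment matrix of $\theta/|\theta|$, which has trace one. Since $|\theta|\ge r$,
\[
\int L_\pi^2\,d\gamma\ge\iint\cosh\ip\theta\vartheta\,d\pi\,d\pi\ge1+\frac{r^4}2\operatorname{tr}\Sigma^2\ge1+\frac{r^4}{2p}.
\]
Thus $\kappa\le(2p)^{1/4}$.\qed

\subsection{Proof of Theorem~\ref{thm:adapt}}

We first construct an upper confidence bound for $\|\theta\|_W$ from an observation $z\sim N(\theta,I_p)$. Put $r=21\kappa$. By Proposition~\ref{prop:kappa}, $r/2>\kappa_B$ for $B=2^{108}$. Corollary~\ref{cor:risk} with $s=1/4$ gives $\risk(\Theta_r)\le1/16$. Fix a test $\psi$ of $0$ against $\Theta_r$ with both error probabilities at most $1/8$. The total variation distance between $N(\theta,I_p)$ and $\gamma$ is at most $|\theta|/2$, so $\E_\theta\psi\le1/4$ for $|\theta|\le1/4$.

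For each integer $k\ge k_0=\lceil8\log(36/\alpha)\rceil$, draw fresh independent $\xi_1,\dots,\xi_k\sim\gamma$ with average $\bar\xi$. The vectors $z/\sqrt k+\xi_i-\bar\xi$ are independent with law $N(\theta/\sqrt k,I_p)$. Apply $\psi$ to each of them, and say that stage $k$ accepts if fewer than half of these tests reject. By Hoeffding's inequality, stage $k$ accepts with probability at most $e^{-k/8}$ if $\|\theta\|_W\ge r\sqrt k$, and with probability at least $1-e^{-k/8}$ if $|\theta|\le\sqrt k/4$. Let $\hat k$ be the first accepting stage and $U=r\hat k^{1/2}$. Since $\sum_{k\ge k_0}e^{-k/8}\le9e^{-k_0/8}\le\alpha/4$,
\begin{equation}\label{eq:U}
\P_\theta(U\le\|\theta\|_W)\le\frac\alpha4,\qquad
\P_\theta\Big(U>r\sqrt{k_0+16|\theta|^2+1}\Big)\le\frac\alpha{36}.
\end{equation}

Now condition on $y_1$. Choose $a\in\hat S$, let $\Pi$ be the orthogonal projection onto $\hat S-a$, and write $y_2=\mu+\sqrt2Z$. With a fresh $\xi'\sim\gamma$, put
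\[
\hat\mu=a+\Pi(y_2-a),\qquad z=\frac{(I-\Pi)(y_2-a)}{\sqrt2}+\Pi\xi',\qquad\theta=\frac{(I-\Pi)(\mu-a)}{\sqrt2}.
\]
Then $z\sim N(\theta,I_p)$, $|\theta|=\dist(\mu,\hat S)/\sqrt2$ and $\mu-\hat\mu=\sqrt2(\theta-\Pi Z)$. Let
\[
H=\sqrt2\Big(U+\sqrt{\dim\hat S}+\sqrt{2\log(4/\alpha)}\Big).
\]
By \eqref{eq:U} and Gaussian concentration of $|\Pi Z|$, we have $\|\mu-\hat\mu\|_W\le H$ with probability at least $1-\alpha/2$. The intersections of $\ip w{\hat\mu}\pm H$ with the POSI intervals of level $1-\alpha/2$ are therefore valid. On the event $\|\mu-\hat\mu\|_W\le H$ their margin is at most $2H$. The claim follows from the second part of \eqref{eq:U} and $\kappa\ge\sqrt{\log2}$.\qed

\section{Proofs for Section~\ref{sec:appl}}\label{app:appl}

\subsection{Proof of Proposition~\ref{prop:orth}}

We may take $W=\{e_1,\dots,e_p\}$. For $r>0$ put
\[
f(x)=\frac{\sum_{i=1}^p\big(e^{-r^2/2}\cosh(rx_i)-1\big)}{\cosh(r^2)-1}.
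\]
The $i$-th summand has mean $\cosh(r\theta_i)-1$ under $\theta$, and variance $\cosh(r^2)-1$ under $0$. Thus $\E_\theta f\ge1$ on $\Theta_r$, and \eqref{eq:dual} gives $\En(\Theta_r)\ge1+(\cosh(r^2)-1)/p$. Together with \eqref{eq:spike}, this shows $\kappa_B^2=\log p+O(1)$. Letting $s\uparrow1/2$ in \eqref{eq:main}, we get $\limsup R_{\alpha,\beta}/\sqrt{2\log p}\le1$.

The lower bound is the classical calculation for a single spike. Fix $c<1$, put $r=c\sqrt{2\log p}$, and let $\pi$ be uniform on $re_1,\dots,re_p$. Under $\gamma$, $L_\pi$ is an average of $p$ independent variables with mean one. For $t\in(1,2]$ with $tc^2<1$, symmetrization gives
\[
\int|L_\pi-1|^t\,d\gamma\lesssim p^{1-t}e^{t(t-1)r^2/2}=p^{(t-1)(tc^2-1)}\to0 .
\]
Hence $\omega(\pi)\to1$, and \eqref{eq:lower} gives $R_{\alpha,\beta}\ge r$ for large $p$.

Every probability measure $\pi'$ on these $p$ points has $\iint e^{s\ip\theta\vartheta}\,d\pi'\,d\pi'\ge e^{sr^2}/p=p^{2sc^2-1}$. This diverges when $s>1/2$ and $c$ is close to one, which proves the assertion about Theorem~\ref{thm:converse}. For the assertion about Corollary~\ref{cor:risk}, take $s=\lambda^{-2}$ and the set $\{re_i/\lambda:i\le p\}$.\qed

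\subsection{Proof of Proposition~\ref{prop:explicit}}

Condition on $y_1$ and put $\theta=(\mu-\hat\mu)/\sqrt2$. The statistic $S=\frac12|y_2-\hat\mu|^2-p$ has mean $|\theta|^2$ and variance $2p+4|\theta|^2$. By Chebyshev's inequality, with probability at least $1-\alpha/2$,
\[
\big|S-|\theta|^2\big|\le2\sqrt{p/\alpha}+\sqrt{8/\alpha}\,|\theta|\le c_\alpha+|\theta|^2/2 .
\]
On this event, $|\hat\mu-\mu|^2\le\hat r^2\le3|\hat\mu-\mu|^2+8c_\alpha$. Unconditionally, a union bound gives $\max_j|\ip{v_j}{y-\mu}|\le\sqrt{2\log(4p/\alpha)}$ with probability at least $1-\alpha/2$.

The center of \eqref{eq:explicit} differs from its target by $\ip{v_j}{y-\mu}+\ip{w-v_j}{\hat\mu-\mu}$. When both events occur, all targets are therefore covered, and the margin is at most the largest length.\qed

\subsection{Proof of Theorem~\ref{thm:random}}

With probability at least $1-2e^{-p/2}$, all singular values of $X$ lie within $2\sqrt p$ of $\sqrt n$ \citep[Theorem~II.13]{DS01}. On this event,
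\[
\varepsilon:=\|X'X/n-I_p\|_{\mathrm{op}}\le8\sqrt{p/n}.
\]
Choose $C_0$ so large that the right-hand side is at most $1/11$. Write $X_J$ for the columns with indices in $J$, and $P_J$ for the projection onto their span.

For $j\notin J$ we have $|X_J'X_j|\le n\varepsilon$, and hence $|P_Jv_j|\le\varepsilon/(1-\varepsilon)$. The angle between $v_j$ and $w_{j,J\cup\{j\}}$ is acute and has sine $|P_Jv_j|$. Thus $\delta(X)\le\sqrt2\,\varepsilon/(1-\varepsilon)\lesssim\sqrt{p/n}$. The upper bound on $K_{1-\alpha}$ follows from $\|Z\|_W\le\max_j|\ip{v_j}Z|+\delta(X)|Z|$. The upper bound on $\kappa$ follows from Theorem~\ref{thm:length}(a) and Proposition~\ref{prop:explicit}, applied with $\alpha=1/5$ and $\hat\mu=\mu=0$.

Because $W$ contains an orthonormal basis, $K_{1/2}$ and $\kappa$ are at least of order $\sqrt{\log p}$. By Proposition~\ref{prop:kappa}, it remains to show $K_{1/2}\gtrsim p/\sqrt n$.

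We work in $\R^n$, with $G\sim N(0,I_n)$ independent of $X$ and $u=G/|G|$. For $i=2,\dots,p$, put $a_i=\ip{X_i}{v_1}$ and $b_i=\ip{X_i}u$. Given $X_1$ and $G$, the pairs $(a_i,b_i)$ are independent and bivariate normal, with unit variances and correlation $\ip{v_1}u=o_\P(1)$. Let $J=\{i\ge2:a_ib_i<0\}$. By the law of large numbers,
\[
-\frac1p\sum_{i\in J}a_ib_i\to\frac1\pi,\qquad\frac{|a|^2}p\to1,\qquad\frac{|b|^2}p\to1
\]
in probability. Moreover, $\|n(X_J'X_J)^{-1}-I\|_{\mathrm{op}}\le\varepsilon/(1-\varepsilon)\le1/10$. Since $1/\pi-1/10>1/5$, with probability tending to one,
\[
-\ip{P_Jv_1}u=-a_J'(X_J'X_J)^{-1}b_J\ge\frac p{5n}.
\]
Both $v_1$ and $(I-P_J)v_1$ are multiples of elements of $W$ and have length at most one. Therefore
\[
2\|G\|_W\ge\ip{(I-P_J)v_1}G-\ip{v_1}G\ge\frac{p\,|G|}{5n}.
\]
Hence $\|G\|_W\ge p/(11\sqrt n)$ with probability tending to one. The same then holds for $K_{1/2}$, which is the conditional median of $\|G\|_W$ given $X$.\qed

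\subsection{Proof of Proposition~\ref{prop:unknown}}

We move part of the noise into the mean. This device is also used by \citet{Baraud04}, and by \citet{BPS20} to show that the variance cannot be estimated consistently. For $t\in(0,1)$, write
\[
Y=m+\sigma tG+\sigma\sqrt{1-t^2}\,G'
\]
with independent $G,G'\sim N(0,I_n)$. Given $G$, the law of $Y$ belongs to the class over which the intervals are valid. With probability at least $1-\alpha$, they therefore contain the targets corresponding to the mean $m+\sigma tG$. On that event, their margin at $m$ is at least $t\|G\|_W$. Thus $\P(\Delta\le h)\le\alpha+\P(t\|G\|_W\le h)$, and the claim follows as $t\uparrow1$.\qed

\end{document}
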